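\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\Ker}{\mathrm{Ker}}
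\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\Nm}{\mathrm{N}}

\begin{document}

\title[Distribution of slopes in higher rank]{Distribution of slopes in higher rank via Wronskians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a definite unitary group in $n$ variables which is isomorphic to $\GL_n(\bQ_p)$ at a place above $p$. We determine the limiting joint distribution of the slopes of the $U_p$ operators on automorphic forms for $G$ with regular tame nebentypus, as the weight grows: it is the Duistermaat--Heckman measure. For any tame nebentypus, and for level prime to $p$, we determine it in the region where the $i$-th slope is less than $(\lambda_i-\lambda_{i+1})/(p+1)$, with $\lambda$ the weight. This extends Gouv\^ea's distribution law to every rank. No hypothesis on residual Galois representations is needed, and the error term saves a power of the weight.
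\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Fix a prime $p$ and an integer $n\geq 2$. We write $v_p$ for the valuation of $\bC_p$ with $v_p(p)=1$ and put $|x|=p^{-v_p(x)}$. All logarithms are to the base $p$.

Katz used the canonical subgroup of an elliptic curve to set up a spectral theory of the operator $U_p$ (\cite{Ka}). Canonical subgroups in higher dimension, as constructed by Fargues and Hattori among others (\cite{Fa}, \cite{Ha}), were meant to carry this theory over to general reductive groups, and the theory now exists for many groups (see for example \cite{AIP}, \cite{Ch}). Much less is known about the spectrum itself. The basic question is where the slopes, namely the valuations of the eigenvalues, are located.

For elliptic modular forms of weight $k$ and fixed level prime to $p$, Gouv\^ea conjectured that the numbers $v_p(a_p)/k$ become uniformly distributed in $[0,1/(p+1)]$ as $k\to\infty$ (\cite{Go}). Liu, Truong, Xiao and Zhao proved this for residual representations which are reducible and sufficiently generic at $p$, by means of the ghost conjecture of Bergdall and Pollack (\cite{BP}, \cite{LTXZ}; see also \cite{Wa}). Near the boundary of weight space there are precise results for $\GL_2$ (\cite{LWX}, \cite{RZ}). For definite unitary groups in $n\geq 3$ variables, Chenevier gave a lower bound for the Newton polygon of $U_p$ (\cite{Ch}), and Ye obtained, near the boundary, upper and lower bounds with the same order of growth but different constants (\cite{Ye}). We know of no earlier asymptotic formula for slopes when $n\geq 3$. The purpose of this paper is to prove one for every $n$.

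Our setting is as follows. Let $F$ be a CM field which is unramified at all finite places over its maximal totally real subfield $F^+$. Let $G$ be a unitary group in $n$ variables for $F/F^+$ which is compact at the infinite places and quasi-split at the finite places. Let $\frp$ be a place of $F^+$ which splits in $F$ and satisfies $F^+_\frp=\bQ_p$, and identify $G(F^+_\frp)$ with $\GL_n(\bQ_p)$. We fix a level $K^\frp=\prod_{v\neq\frp}K_v$ such that $K_v$ is hyperspecial for every inert $v$ and torsion free for some $v$. The letter $C$ denotes positive constants, not always the same, which depend only on these data.

For a dominant $\lambda\in\bZ^n$, let $V_\lambda$ be the irreducible representation of $\GL_n$ of highest weight $\lambda$. A weight for $G$ is a family $(\lambda_\tau)$ of such elements indexed by the embeddings $\tau:F^+\to\bar\bQ_p$. It defines a representation $V=\bigotimes_\tau V_{\lambda_\tau}^\vee$ of $G(F^+\otimes\bQ_p)$. We write $\lambda=(\lambda_1,\ldots,\lambda_n)$ for the component at the embedding which induces $\frp$, and we always assume $\lambda_1>\cdots>\lambda_n$. The size of the weight is measured by $s=p+\max_{\tau,a}|\lambda_{\tau,a}|_\infty$.

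Let $\cA$ be the space of locally constant functions $\phi:G(\bA_{F^+}^\infty)/K^\frp\to V$ with $\phi(\gamma g)=\gamma\phi(g)$ for $\gamma\in G(F^+)$. The group $\GL_n(\bQ_p)$ acts on it by right translation. Let $I\subseteq \GL_n(\bZ_p)$ be the upper triangular Iwahori subgroup. Characters $\chi_1,\ldots,\chi_n$ of $\bF_p^\times$ define a character $\chi(g)=\prod_a\chi_a(g_{aa})$ of $I$. We let $S(\chi)$ be the $\chi$-eigenspace of $I$ in $\cA$, and $S^\ur$ the subspace fixed by $\GL_n(\bZ_p)$. Put $\omega_i=(1^i,0^{n-i})$ and $t_i=\mathrm{diag}(p\cdot 1_i,1_{n-i})$. For $1\leq i\leq n-1$, the operators
\[
U_i=p^{\langle\lambda,\omega_i\rangle}\sum_{B}\begin{pmatrix}1_i&B\\0&1_{n-i}\end{pmatrix}t_i,\qquad
T_i=p^{\langle\lambda,\omega_i\rangle}[\GL_n(\bZ_p)t_i\GL_n(\bZ_p)]
\]
form commuting families on $S(\chi)$ and $S^\ur$, respectively. Here $B$ runs over the matrices with entries in $\{0,\ldots,p-1\}$. The \emph{slope} of a system of eigenvalues of either family is the vector of its $n-1$ valuations. Let $m_\chi$ be the probability measure on $\bR^{n-1}$ given by the slopes on $S(\chi)$, counted with algebraic multiplicity.

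For a weight $\mu$ of $V_\lambda$, we put $d_i(\mu)=\langle\lambda-\mu,\omega_i\rangle\geq 0$. Let $m_\lambda$ be the probability measure given by the vectors $d(\mu)=(d_i(\mu))_i$, counted with the multiplicity of $\mu$ in $V_\lambda$. Suppose that $s\to\infty$ and $\lambda/s\to\kappa\in\bR^n$. By Kirillov's character formula, $m_\lambda$ rescaled by $1/s$ then converges to the Duistermaat--Heckman measure $\mathrm{DH}_\kappa$ (see \cite{He}). This is the law of the vector
\[
\Big(\sum_{a\leq i}(\kappa_a-H_{aa})\Big)_{1\leq i\leq n-1},
\]
where $H$ is a Haar random Hermitian matrix with eigenvalues $\kappa$. Finally, for $\xi,x\in\bR^{n-1}$ we put
\[
\Phi_\xi(x)=\max(0,\xi_1-x_1,\ldots,\xi_{n-1}-x_{n-1}).
\]

\begin{thm}\label{main}
Put $h_i=\infty$ if $\chi_a\neq\chi_b$ whenever $a\leq i<b$, and $h_i=(\lambda_i-\lambda_{i+1})/(p+1)$ otherwise.
\begin{enumerate}
\item\label{main-quant} For any $\xi\in\bR^{n-1}$ with $\xi_i\leq h_i$ for all $i$, we have
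\[
0\leq\int\Phi_\xi\,dm_\lambda-\int\Phi_\xi\,dm_\chi\leq Cs^{1/2}\log s.
\]
\item\label{main-reg} Suppose that $\chi_1,\ldots,\chi_n$ are pairwise distinct. Along any sequence of weights with $s\to\infty$ and $\lambda/s\to\kappa$, the measure $m_\chi$ rescaled by $1/s$ converges weakly to $\mathrm{DH}_\kappa$.
\item\label{main-box} For arbitrary $\chi$, the same convergence holds against continuous functions with compact support in
\[
\Omega_\kappa=\{x\in\bR^{n-1}\mid x_i<(\kappa_i-\kappa_{i+1})/(p+1)\text{ for all }i\}.
\]
\end{enumerate}
\end{thm}

For forms which are unramified at $\frp$, this has the following consequence.

\begin{cor}\label{unram}
Along any sequence of weights with $s\to\infty$ and $\lambda/s\to\kappa$, and for any continuous function $f$ with compact support in $\Omega_\kappa$, we have
\[
\frac{1}{\dim S^\ur}\sum_{\nu}f(\nu/s)\longrightarrow[\GL_n(\bZ_p):I]\int f\,d\mathrm{DH}_\kappa.
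\]
Here $\nu$ runs over the finite slopes of $(T_1,\ldots,T_{n-1})$ on $S^\ur$, with multiplicity.
\end{cor}

Suppose $\kappa_1>\cdots>\kappa_n$. For $n=2$, the corollary is the uniform law predicted by Gouv\^ea, and $\Omega_\kappa$ carries all the mass. In general, put $D=n(n-1)/2$. The weight multiplicities in our region are given by Kostant's partition function, so $\mathrm{DH}_\kappa(\Omega_\kappa)$ is $(p+1)^{-D}$ times a positive number depending only on $\kappa$. Since $[\GL_n(\bZ_p):I]\geq p^D$, the corollary locates a proportion of the slopes on $S^\ur$ which is bounded below independently of $p$. It also gives a Weyl law: if $h/s$ tends to a positive limit less than $\min_i(\kappa_i-\kappa_{i+1})/(p+1)$, then the number of slopes on $S^\ur$ with $\sum_i\nu_i\leq h$ is asymptotic to
\[
\frac{\dim S(1)}{\dim V_\lambda}\cdot\frac{h^D}{D!\cdot 1!\,2!\cdots(n-1)!}.
\]
For $n\geq3$, we do not determine the distribution of the slopes on $S^\ur$ outside $\Omega_\kappa$.

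The first inequality of Theorem \ref{main} (\ref{main-quant}) is an easy bound of the type ``Newton above Hodge''. The second one rests on two ideas.

The first idea is local. We let the norm on $V$ vary over an apartment of the building of $\GL_n(\bQ_p)$ and write a power of $U_i$ as a walk along a straight line. Crossing a wall involves only $\SL_2$. By counting the zeros of a Wronskian, we show that the rate at which a form decays along the line can increase only by $O(\log s)$ at each wall. The bound $1/(p+1)$ comes out of this count. The count is modelled on the Pl\"ucker formula as used by Eisenbud and Harris (\cite{EH}), and the estimate which makes it quantitative is in the spirit of Dwork and Robba (\cite{DR}). In this way we control the elementary divisors of $U_i^q$ for $q$ of size $s^{1/2}$.

The second idea is global. To pass from elementary divisors to eigenvalues, we show that the congruence module of the Hecke algebra away from $p$ has length $O(s\log s)$ per eigenform. For elliptic modular forms, bounds of this kind follow from Sturm's bound and the product formula (see \cite{MP}). We replace Sturm's bound by Rankin--Selberg theory, following Duke--Kowalski (\cite{DK}) and Brumley (\cite{Br}).

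\section{Review of automorphic forms on definite unitary groups and their norms}\label{review}

From now on we write $S=S(\chi)$ and $N=\dim S$. Note that $N\leq s^C$. We fix an isomorphism $\bar\bQ_p\simeq\bC$, and we work over a finite extension $L$ of $\bQ_p$ over which $V$ and all the eigenvalues below are defined. No constant will depend on $L$.

\subsection{Norms and volumes}

All norms on $p$-adic vector spaces are ultrametric. Two norms $A$ and $B$ on a finite dimensional $L$-vector space have a common orthogonal basis $(e_l)$ (\cite{GI}). Let $\sigma_1\geq\sigma_2\geq\cdots$ be the numbers $\log(A(e_l)/B(e_l))$ and put $\vol(A/B)=\sum_l\sigma_l$. This is the logarithm of the ratio of the norms induced on the top exterior power. We use the following standard facts.
\begin{enumerate}
\item[(N1)] If $A\geq p^xB$ on a subspace of dimension $m$, then $\sigma_m\geq x$.
\item[(N2)] For any subspace, $\vol(A/B)$ is the sum of the volumes for the norms induced on the subspace and on the quotient. In particular, if $A\geq B$, then restriction to a subspace does not increase $\vol(A/B)$.
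\end{enumerate}

\subsection{Base change}\label{BC}

The space $\cA\otimes\bC$ is a direct sum of spaces $(\pi^\infty)^{K^\frp}$, where $\pi$ is an automorphic representation of $G$ with $\pi_\infty\simeq V^\vee$.

\begin{thm}[\cite{La}, Corollaire 5.3; see also \cite{Gu}, Section 2]
For any such $\pi$, there exist conjugate self-dual discrete automorphic representations $\Pi_l$ of $\GL_{n_l}(\bA_F)$ with $n=n_1+\cdots+n_m$, such that $\Pi=\Pi_1\boxplus\cdots\boxplus\Pi_m$ has the following properties. We have $\Pi_w\simeq\pi_v$ for every finite place $v=ww^c$ which splits in $F$. The component $\Pi_w$ is unramified above every inert place where $\pi$ is unramified. The infinitesimal character of $\Pi_\infty$ is the base change of that of $\pi_\infty$.
\end{thm}

Since $\lambda$ is strictly dominant, the entries of one component of this infinitesimal character differ pairwise by at least two. Hence the $\Pi_l$ are pairwise non-isomorphic, and they are cuspidal by the M\oe glin--Waldspurger classification. Each of them becomes regular algebraic after a twist by a unitary conjugate self-dual Hecke character. Therefore it is tempered at all finite places (\cite[Theorem 1.2]{Car}).

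Let $\cF$ be the set of those $\Pi$ which arise from $S$. We obtain a decomposition
\[
S=\bigoplus_{\Pi\in\cF}S_\Pi
\]
which is stable under the $U_i$. The representation $\pi_\frp$ is determined by $\Pi$, and its $\chi$-eigenspace for $I$ has dimension at most $n!$. Thus the minimal polynomial of $U_i$ on $S_\Pi$ has degree at most $n!$. As the level is fixed, the arithmetic conductors of the $\Pi_l$ are bounded, and their analytic conductors are at most $s^C$.

\subsection{Norms attached to the apartment}\label{apt}

Let $V(\mu)\subseteq V$ be the subspace on which the diagonal torus of $\GL_n(\bQ_p)$ acts by $-\mu$. Take a lattice in $V_\lambda^\vee$ stable under the group scheme $\GL_n$ over $\bZ_p$, and a lattice stable under $\prod_{v\mid p,\,v\neq\frp}K_v$ in the product of the other factors of $V$. Their tensor product defines a norm $|\cdot|_0$ on $V$, for which the $V(\mu)$ are orthogonal and the divided powers of the root vectors have norm at most one. For $y\in\bR^n$, we put
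\[
\Big|\sum_\mu v_\mu\Big|_y=\max_\mu p^{-\langle\lambda-\mu,y\rangle}|v_\mu|_0,\qquad
\|\phi\|_y=\max_g|g_p^{-1}\phi(g)|_y,
\]
where $v_\mu\in V(\mu)$, $\phi\in\cA$, and $g_p$ is the component of $g$ in $G(F^+\otimes\bQ_p)$. Then, for $1\leq i\leq n$,
\begin{equation}\label{shift}
\|p^{\langle\lambda,\omega_i\rangle}t_i\phi\|_y=\|\phi\|_{y+\omega_i}.
\end{equation}

Let $P_y$ be the parahoric subgroup consisting of the $g\in\GL_n(\bQ_p)$ with unit determinant and $v_p(g_{ab})+y_a-y_b\geq0$ for all $a,b$. It is generated by diagonal and elementary matrices. By expanding the latter in divided powers, we see that $P_y$ preserves $|\cdot|_y$ and $\|\cdot\|_y$.

The walls are the hyperplanes on which some $y_a-y_b$ with $a\neq b$ takes a fixed integer value, and the alcoves are the components of their complement. For $y$ in an alcove $\fra$, the group $P_y=I_\fra$ depends only on $\fra$, and $g\mapsto\prod_a\chi_a(g_{aa})$ is a character of it. Let $S_\fra\subseteq\cA$ be the eigenspace for this character. We have $S=S_{\fra_0}$, where $\fra_0$ is given by $0<y_a-y_b<1$ for $a<b$.

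The groups $G(F^+)\cap gK^\frp P_yg^{-1}$ are finite and torsion free, hence trivial. Thus, if $g$ runs over representatives of $G(F^+)\backslash G(\bA^\infty_{F^+})/K^\frp I_\fra$, the vectors $g_p^{-1}\phi(g)$ identify $S_\fra$ with a direct sum of copies of $V$. We call them the \emph{coordinates} of $\phi$. For every $y$ in the closure of $\fra$, the norm $\|\phi\|_y$ is the maximum of their norms $|\cdot|_y$. This holds for any choice of representatives.

Let $\fra^-$ and $\fra^+$ be alcoves adjacent along the wall $y_a-y_b+m=0$, where $a<b$, $m\in\bZ$ and $\fra^+$ is on the positive side. Let $z$ be a point of their common face which lies on no other wall. We embed $\SL_2$ in the rows and columns $a,b$ of $\GL_n$ by
\[
\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}\mapsto\begin{pmatrix}\alpha&p^m\beta\\ p^{-m}\gamma&\delta\end{pmatrix}.
\]
Then $\SL_2(\bZ_p)\subseteq P_z$ acts transitively on $P_z/I_{\fra^\pm}\simeq\bP^1(\bF_p)$. Its intersection with $I_{\fra^+}$ (\textit{resp.} $I_{\fra^-}$) consists of the matrices which are upper (\textit{resp.} lower) triangular modulo $p$. The matrices $u(\beta)=\left(\begin{smallmatrix}1&\beta\\0&1\end{smallmatrix}\right)$ with $0\leq\beta<p$ represent $I_{\fra^+}/(I_{\fra^+}\cap I_{\fra^-})$, so we obtain an operator
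\[
\Theta=\sum_{\beta=0}^{p-1}u(\beta):S_{\fra^-}\to S_{\fra^+}.
\]

Let $X,Y$ be the standard basis of $\bZ_p^2$. For $j\in\bP^1(\bF_p)$, fix a primitive vector $\ell_j\in\bZ_p^2$ lifting $j$, and elements $k_j^\pm\in\SL_2(\bZ_p)$ with $k_j^-Y=k_j^+X=\ell_j$. As $g$ runs over double coset representatives for $K^\frp P_z$, the $gk_j^\pm$ are representatives for $K^\frp I_{\fra^\pm}$. We say that the resulting coordinates are \emph{adapted to the wall}. For $\phi\in S_{\fra^-}$ and one such $g$, put
\[
f_j^-=g_p^{-1}\phi(gk_j^-),\qquad f_j^+=g_p^{-1}(\Theta\phi)(gk_j^+).
\]
The corresponding coordinates of $\phi$ and $\Theta\phi$ are $(k_j^-)^{-1}f_j^-$ and $(k_j^+)^{-1}f_j^+$. With $\psi=\chi_a\chi_b^{-1}$, we have
\begin{equation}\label{radon}
f_j^+=\sum_{l\neq j}\psi(\det(\ell_j,\ell_l))f_l^-.
\end{equation}
Indeed, write $k_j^+u(\beta)=k_l^-k$, where $k$ is lower triangular modulo $p$ with diagonal $(\alpha,\alpha^{-1})$. Each $l\neq j$ occurs for exactly one $\beta$, and $\det(\ell_j,k_j^+u(\beta)Y)=1$ gives $\alpha\equiv\det(\ell_j,\ell_l)$.

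Let $R$ be the matrix of (\ref{radon}); its diagonal is zero. If $\psi\neq1$, then $R\,{}^t\!\bar R=p$ by the orthogonality of characters. If $\psi=1$, then $R=J-1$ and $R^{-1}=p^{-1}J-1$, where all the entries of $J$ are one. In both cases,
\begin{equation}\label{thetanorm}
p^{-1}\|\phi\|_z\leq\|\Theta\phi\|_z\leq\|\phi\|_z.
\end{equation}

Fix $y^0\in\fra_0$ such that the numbers $y^0_a-y^0_b$ for $a<b$ are distinct, and write $\|\cdot\|=\|\cdot\|_{y^0}$. For a given $i$, the ray $y(\tau)=y^0+\tau\omega_i$ meets the walls one at a time, at times $0<\tau_1<\tau_2<\cdots$. These walls satisfy $a\leq i<b$, and there are $r=i(n-i)$ of them per unit of time. Let $\Theta_1,\Theta_2,\ldots$ be the associated operators. The first $r$ walls have $m=-1$, so the definition of $U_i$ reads $U_i=p^{\langle\lambda,\omega_i\rangle}t_i\Theta_r\cdots\Theta_1$. Since $\Theta_lt_i=t_i\Theta_{l+r}$, we obtain
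\begin{equation}\label{walk}
U_i^q=(p^{\langle\lambda,\omega_i\rangle}t_i)^q\,\Theta_{qr}\cdots\Theta_1.
\end{equation}
As $0\leq d_i(\mu)\leq Cs$, the formulas (\ref{shift}), (\ref{thetanorm}) and (\ref{walk}) give
\begin{equation}\label{crude}
p^{-Cs}\|\phi\|\leq\|U_i\phi\|\leq\|\phi\|.
\end{equation}
In particular, all the slopes on $S$ lie in $[0,Cs]^{n-1}$.

\section{Crossing one wall}\label{onewall}

In this section, we show that $\Theta$ cannot move a form concentrated in small values of $d_i$ entirely into larger ones. Let $W_k$ be the space of homogeneous polynomials of degree $k$ in $X,Y$ with the Gauss norm, and put $W_k=0$ for $k<0$. We write $\Wr$ for the Wronskian of polynomials in one variable. It is multilinear and alternating, and satisfies $|\Wr(g_1,\ldots,g_m)|\leq\prod_l|g_l|$.

\begin{lem}\label{wronski}
For each $m\geq1$ there exists a constant $A_m$ such that
\[
|\Wr(g_1,\ldots,g_m)|\geq(k+2)^{-A_m}|g_1\wedge\cdots\wedge g_m|
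\]
for all $g_1,\ldots,g_m\in\bC_p[X]$ of degree at most $k$.
\end{lem}
\begin{proof}
We use induction on $m$, and may assume $m\geq 2$, $k\geq1$ and $|g_1|=1$. After an integral translation of $X$, the polynomial $g_1$ is a unit of $\cO_{\bC_p}[[X]]$. Put $\partial g=g_1g'-g_1'g=g_1^2(g/g_1)'$. We claim that
\[
|\partial g|\geq k^{-1}\dist(g,\bC_pg_1)\quad\text{if }\deg g\leq k.
\]
After subtracting a multiple of $g_1$ and scaling, we may assume $g(0)=0$ and $|g|=1$. Let $e\in[1,k]$ be the order of vanishing at zero of the reduction of $g$. The coefficient of $X^e$ in $g/g_1$ is a unit, so $(g/g_1)'$ has a coefficient of absolute value $|e|\geq1/k$. This proves the claim.

It follows that $|\partial g_2\wedge\cdots\wedge\partial g_m|\geq k^{1-m}|g_1\wedge\cdots\wedge g_m|$. We conclude by the identity
\[
\Wr(g_1,\ldots,g_m)=g_1^{2-m}\,\Wr(\partial g_2,\ldots,\partial g_m),
\]
since the Gauss norm is multiplicative and $\deg\partial g_l\leq2k$.
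\end{proof}

Put $c=(p+1)^2$.

\begin{prop}\label{rankone}
There exists a constant $A$, depending only on $p$ and the $\ell_j$, with the following property. Let $0\leq e\leq k$ be integers, and suppose that either $\psi\neq1$ or $(p+1)e+pc\leq k$. Take $f_j^-\in\ell_j^{k-e}W_e$ for $j\in\bP^1(\bF_p)$ and define $f_j^+$ by \textup{(\ref{radon})}. Then
\[
\max_j\dist(f_j^+,\ell_j^{e+c}W_{k-e-c})\geq(k+2)^{-A}\max_j|f_j^-|.
\]
\end{prop}
\begin{proof}
After a substitution in $\GL_2(\cO_{\bC_p})$, we may put $Y=1$ and assume that $\ell_j$ is a unit multiple of $X-z_j$, where the $z_j\in\cO_{\bC_p}$ have distinct reductions. Put $b^-=k-e$ and $b^+=e+c$.

Suppose that the assertion is false. Then, for some fixed $\psi$, there is a sequence of data $(k,e,(f_j^-))$ indexed by $t=1,2,\ldots$ with $\max_j|f_j^-|=1$, for which the left-hand side is less than $(k+2)^{-t}$. Fix a non-principal ultrafilter; all statements on sequences are meant to hold on a set of indices belonging to it. We call a sequence \emph{moderate} if its norm is at most $(k+2)^A$ for some $A$, and \emph{negligible} if its norm is at most $(k+2)^{-A}$ for every $A$. The moderate scalars modulo the negligible ones form a field $\bK$ containing $\bC_p$. The moderate polynomials of degree at most $k$ modulo the negligible ones form a $\bK$-vector space.

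Let $M$ be the span of the classes $[f_j^-]$ and put $m=\dim M$, so that $1\leq m\leq p+1$. Since $R$ is invertible, the $[f_j^+]$ also span $M$. The class $[f_j^\pm]$ has a representative divisible by $(X-z_j)^{b^\pm}$. Let $\delta_j$ be the dimension of the span of $[f_j^-]$ and $[f_j^+]$. Put $w_j=b^-+b^+$ if $\delta_j=2$, and $w_j=0$ if $\delta_j=0$. If $\delta_j=1$, let $w_j$ be the largest of the $b^\pm$ for which $[f_j^\pm]\neq0$. We claim that
\begin{equation}\label{count}
\sum_jw_j\geq m(k+c).
\end{equation}

First note that (\ref{count}) follows if $\sum_j\delta_j\geq2m$. Indeed, if $b^-\geq b^+$, then
\[
\sum_jw_j=(b^--b^+)\,\#\{j\mid[f_j^-]\neq0\}+b^+\sum_j\delta_j\geq m(b^-+b^+),
\]
and the case $b^+\geq b^-$ is symmetric. We now distinguish three cases.

Suppose $\psi\neq1$. Let $Z\subseteq\bK^{p+1}$ be the space of relations among the $[f_j^-]$, and let $H_j$ be the plane spanned by the $j$-th standard vector and the $j$-th row of $R$. Then $\delta_j=2-\dim(Z\cap H_j)$. These subspaces are defined over a finitely generated field, which we embed in $\bC$. The matrix $p^{-1/2}R$ is unitary with zero diagonal, so the orthogonal projections onto the $H_j$ add up to twice the identity. Taking the trace against the orthogonal projection onto $Z$ gives $\sum_j\dim(Z\cap H_j)\leq2\dim Z$. Hence $\sum_j\delta_j\geq2m$.

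Suppose $\psi=1$ and $\Sigma=\sum_j[f_j^-]\neq0$. Since $[f_j^+]=\Sigma-[f_j^-]$, the sum $\sum_j\delta_j$ equals $p+1$ plus the number of $j$ for which $[f_j^-]$ is non-zero in $M/\bK\Sigma$. These images span a space of dimension $m-1$ and add up to zero. So, if $m\geq2$, at least $m$ of them are non-zero. Thus $\sum_j\delta_j\geq2m$, and this is also clear for $m=1$.

Suppose $\psi=1$ and $\Sigma=0$. Then at least $m+1$ of the $[f_j^-]$ are non-zero, and $m\leq p$. By the assumption on $e$,
\[
\sum_jw_j\geq(m+1)(k-e)\geq mk+k-(p+1)e\geq m(k+c).
\]
This proves (\ref{count}).

Now choose $g_1,\ldots,g_m$ among the $f_j^-$ whose classes form a basis of $M$. Their exterior product is not negligible. Otherwise the smallest elementary divisor of the matrix $(g_1,\ldots,g_m)$ would be negligible, which gives a non-trivial relation over $\bK$. By Lemma \ref{wronski}, the polynomial $Q=\Wr(g_1,\ldots,g_m)$ is not negligible.

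For each $j$, the space $M$ has a basis represented by polynomials whose orders of vanishing at $z_j$ add up to at least $w_j$. Their Wronskian vanishes at $z_j$ to order at least $w_j-m(m-1)$. Up to a negligible error, it is the product of $Q$ and a moderate scalar which is not negligible. Hence, after scaling $Q$ to norm one, its reduction is a non-zero polynomial of degree at most $mk$ which vanishes at $\bar z_j$ to order at least $w_j-m(m-1)$ for every $j$. But (\ref{count}) gives
\[
\sum_j(w_j-m(m-1))\geq mk+m(c-(p+1)p)>mk,
\]
a contradiction.
\end{proof}

We return to the wall and the point $z$ of Subsection \ref{apt}. Let $\sE$ and $\sF$ be the standard raising and lowering elements of the Lie algebra of the embedded $\SL_2$. Their divided powers $\sE^{(r)}$ and $\sF^{(r)}$ have norm at most one for $|\cdot|_z$. Choose an orthogonal basis of $\Ker(\sF)\subseteq V$ consisting of weight vectors. A basis vector $u\in V(\mu)$ generates a copy of $W_{k(u)}$, where $k(u)=\mu_a-\mu_b\leq 2s$. We obtain an isomorphism of representations of $\SL_2$
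\begin{equation}\label{strings}
\bigoplus_uW_{k(u)}\to V,\qquad X^rY^{k(u)-r}\mapsto\binom{k(u)}{r}^{-1}\sE^{(r)}u.
\end{equation}
We give $W_{k(u)}$ the Gauss norm multiplied by $|u|_z$.

\begin{lem}\label{split}
The map \textup{(\ref{strings})} and its inverse have norm at most $s^C$.
\end{lem}
\begin{proof}
By Kummer's theorem, $|\binom kr|\geq1/k$ for $k\geq1$ and $0\leq r\leq k$. This gives the first bound. For the second, it suffices to consider a weight vector $v=\sum_r\sE^{(r)}u_r$, where $u_r\in\Ker(\sF)$ has $\SL_2$-weight $-k_r$ and $r\leq k_r$. On vectors of $\SL_2$-weight $-k\leq0$, the projection onto $\Ker(\sF)$ along $\sE V$ is the extremal projector (\cite{AST})
\[
\mathsf{P}=\sum_{l\geq0}(-1)^l\binom{k+l+1}{l}^{-1}\sE^{(l)}\sF^{(l)}.
\]
Only the terms with $l\leq 2s$ contribute, so its norm is at most $s^C$. Since $\mathsf{P}\sF^{(r)}v=\binom{k_r}{r}u_r$, we obtain $|u_r|_z\leq s^C|v|_z$.
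\end{proof}

Fix $i$ with $a\leq i<b$. Write $V=V^{\leq h}\oplus V^{>h}$, where $V^{\leq h}$ is the sum of the $V(\mu)$ with $d_i(\mu)\leq h$ and $V^{>h}$ is the sum of the others. Using coordinates adapted to the wall, we decompose any element of $S_{\fra^\pm}$ accordingly as $\phi=\phi^{\leq h}+\phi^{>h}$.

\begin{prop}\label{transv}
There exists a constant $C_1$ such that, for any $h\leq h_i-c$ and any $\phi\in S_{\fra^-}$ with $\phi=\phi^{\leq h}$, we have
\[
\|(\Theta\phi)^{\leq h+c}\|_z\geq s^{-C_1}\|\phi\|_z.
\]
\end{prop}
\begin{proof}
By Lemma \ref{split}, we may treat separately each representative $g$ and each summand $W_k$ of (\ref{strings}). Let the summand be generated by $u\in V(\mu)$, and put $d=d_i(\mu)$. The value of $d_i$ on the monomial $X^rY^{k-r}$ is $d+r$. If $d>h$, the components of the $f_j^-$ in $W_k$ vanish. Otherwise, put $e=\min(k,\lfloor h-d\rfloor)$. The component of $(k_j^-)^{-1}f_j^-$ is divisible by $Y^{k-e}$, so that of $f_j^-$ is divisible by $\ell_j^{k-e}$.

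We check the hypothesis of Proposition \ref{rankone} when $\psi=1$. In this case $h_i=(\lambda_i-\lambda_{i+1})/(p+1)$. The sum of any $l$ entries of $\mu$ is at most $\lambda_1+\cdots+\lambda_l$. Using this for $l=i\mp1$, we get $\mu_a\geq\lambda_i-d$ and $\mu_b\leq\lambda_{i+1}+d$. Thus
\[
(p+1)e\leq(p+1)(h_i-c-d)\leq\lambda_i-\lambda_{i+1}-2d-pc\leq k-pc.
\]

The distance from the component of $f_j^+$ to $\ell_j^{e+c}W_{k-e-c}$ is the norm of the part of the component of $(k_j^+)^{-1}f_j^+$ whose degree in $X$ is less than $e+c$. This part lies in $V^{\leq h+c}$, and the assertion follows from Proposition \ref{rankone}.
\end{proof}

\section{Congruences between eigenforms}\label{congr}

In this section, we bound the failure of the decomposition $S=\bigoplus S_\Pi$ to be orthogonal. Fix a number field $E\subseteq\bar\bQ_p$ containing the conjugates of $F$ and the $(p-1)$-st roots of unity. Then $V$ has an $E$-structure stable under $G(F^+)$, and the forms with values in it give an $E$-structure $S_E$ of $S$.

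\begin{lem}\label{sturm}
There exists a finite set $\cT$ of endomorphisms of $S_E$ with the following properties.
\begin{enumerate}
\item\label{st1} Each $T\in\cT$ has norm at most one for $\|\cdot\|$ and acts on each $S_\Pi$ by a scalar $T(\Pi)$.
\item\label{st2} The $T(\Pi)$ are algebraic integers, all of whose complex conjugates have absolute value at most $s^{Cs}$.
\item\label{st3} The vectors $(T(\Pi))_{\Pi\in\cF}$ for $T\in\cT$ span $L^\cF$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\cP$ be the set of finite places $w\nmid p$ of $F$ lying above a split place $v$ at which $K_v$ is hyperspecial. Identify $K_v$ with $\GL_n(\cO_{F_w})$. For $1\leq i\leq n$, let $T_{w,i}$ be the Hecke operator of $\mathrm{diag}(\varpi_w1_i,1_{n-i})$. It is a sum of at most $(\Nm w)^{ni}$ translations. Its eigenvalue on $S_\Pi$ is $(\Nm w)^{i(n-i)/2}$ times the $i$-th elementary symmetric function of the Satake parameters of $\Pi_w$. For $Z\geq1$, let $\cT_Z$ be the set of monomials $\prod_lT_{w_l,i_l}$ with $\prod_l(\Nm w_l)^{i_l}\leq Z$. We first show that $\cT_Z$ satisfies (\ref{st3}) for some $Z\leq s^C$.

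For $\Pi,\Pi'\in\cF$, let $L^\cP(z,\Pi'\times\tilde\Pi)$ be the product of the Rankin--Selberg Euler factors at the places in $\cP$. All but finitely many of the omitted finite places are inert. By temperedness, the product of their Euler factors is holomorphic and uniformly bounded above and below on $\mathrm{Re}\,z\geq3/4$. The central characters of all the cuspidal constituents are trivial on $\bR_{>0}$, since they are conjugate self-dual. Hence Rankin--Selberg theory gives a constant $A$, depending only on our fixed data, with $\#\cF\leq s^A$ and the following properties.
\begin{itemize}
\item In $\mathrm{Re}\,z\geq3/4$, the only possible pole of $L^\cP(z,\Pi'\times\tilde\Pi)$ is $z=1$. Its order is the number of cuspidal constituents common to $\Pi$ and $\Pi'$.
\item This function has polynomial growth in vertical strips there, and is $O(s^A(1+|z|)^A)$ on $\mathrm{Re}\,z=3/4$ (\cite[Section 1]{Br}).
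\item If $\Pi$ has $m$ constituents, then $|\lim_{z\to1}(z-1)^mL^\cP(z,\Pi\times\tilde\Pi)|\gg s^{-A}$. Indeed, the residue of $L(z,\Pi_l\times\tilde\Pi_l)$ and the values $|L(1,\Pi_l\times\tilde\Pi_{l'})|$ for $l\neq l'$ are bounded below by a negative power of the analytic conductors (\cite[Theorems 3 and 5]{Br}).
\end{itemize}
Fix a smooth function $\eta$ supported in $[1/2,1]$ whose Mellin transform satisfies $\hat\eta(1)=1$. With $m$ the number of constituents of $\Pi$, put
\[
\Gamma(\Pi,\Pi')=\frac1{2\pi\sqrt{-1}}\int_{\mathrm{Re}\,z=2}(z-1)^{m-1}\hat\eta(z)L^\cP(z,\Pi'\times\tilde\Pi)Z^z\,dz.
\]
The function $(z-1)^{m-1}\hat\eta(z)$ is again the Mellin transform of a function supported in $[1/2,1]$. Thus only the Dirichlet coefficients at ideals of norm at most $Z$ contribute. The coefficient at $w^e$ is a homogeneous symmetric polynomial of degree $e$ in the Satake parameters of $\Pi'_w$. Therefore, for fixed $\Pi$, the vector $(\Gamma(\Pi,\Pi'))_{\Pi'}$ is a complex linear combination of the vectors $(T(\Pi'))_{\Pi'}$ with $T\in\cT_Z$.

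We shift the contour to $\mathrm{Re}\,z=3/4$, where the integral is $O(s^AZ^{3/4})$. If $\Pi'\neq\Pi$, they have at most $m-1$ common constituents and no pole is crossed. If $\Pi'=\Pi$, we pick up a residue of absolute value $\gg s^{-A}Z$. Taking $Z$ to be a large constant multiple of $s^{12A}$, the matrix $\Gamma$ is strictly diagonally dominant, hence invertible. This proves (\ref{st3}) for $\cT_Z$.

The property (\ref{st1}) is clear for $\cT_Z$. For a complex embedding of $E$, choose a Hermitian norm on $V$ invariant under the compact group $G(F^+\otimes\bR)$. The supremum norm on forms then shows that the eigenvalues of $T\in\cT_Z$ have absolute value at most $Z^n$. For a place of $E$ above a prime $\ell$, we use the norm $\max_g|g_\ell^{-1}\phi(g)|$ defined by a lattice stable under the level. On the factors of $V$ belonging to places below $\cP$, we take this lattice stable under the group scheme $\GL_n$. Then $T_{w,i}$ has norm at most one if $w\nmid\ell$, and at most $|\ell|^{-Cs}$ if $w\mid\ell$. Taking $C$ integral, we see that the eigenvalues of $(\Nm w)^{Cs}T_{w,i}$ are algebraic integers. Hence we obtain $\cT$ by multiplying each element of $\cT_Z$ by a suitable positive integer which is prime to $p$ and at most $Z^{Cs}$.
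\end{proof}

Let $\|\cdot\|_\Pi$ be the quotient norm of $\|\cdot\|$ for the projection $S\to S_\Pi$. For $\phi=\sum_\Pi\phi_\Pi$, put $\|\phi\|_*=\max_\Pi\|\phi_\Pi\|_\Pi$. Then $\|\cdot\|_*\leq\|\cdot\|$, and by (\ref{crude}) the $U_i$ have norm at most one for $\|\cdot\|_*$.

\begin{prop}\label{congruence}
We have $\vol(\|\cdot\|/\|\cdot\|_*)\leq CNs\log s$.
\end{prop}
\begin{proof}
Number the elements $\Pi^1,\ldots,\Pi^M$ of $\cF$ so that the dimensions $m_k$ of $S_k=S_{\Pi^k}$ are non-increasing, and put $m_{M+1}=0$. By Lemma \ref{sturm}, the $\cO_L$-span of $\cT$ is a lattice $\Lambda\subseteq\cO_L^M$ of full rank. Among the elements of $\Lambda$ whose first $k-1$ entries vanish, choose one, say $\theta_k$, whose $k$-th entry $\delta_k$ has minimal valuation.

Filter $S$ by the subspaces $S_{\geq k}=\bigoplus_{l\geq k}S_l$. The norm induced by $\|\cdot\|_*$ on the graded piece $S_k$ is $\|\cdot\|_{\Pi^k}$. If $\phi\in S$ lifts an element of $S_k$, then so does $\delta_k^{-1}\theta_k\phi\in S_{\geq k}$. Hence the norm induced by $\|\cdot\|$ on this graded piece is at most $|\delta_k|^{-1}\|\cdot\|_{\Pi^k}$. By (N2),
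\begin{equation}\label{abel}
\vol(\|\cdot\|/\|\cdot\|_*)\leq\sum_km_kv_p(\delta_k)=\sum_r(m_r-m_{r+1})\sum_{k\leq r}v_p(\delta_k).
\end{equation}

Suppose $m_r>m_{r+1}$, and let $\Delta$ be a non-zero $r\times r$ minor of the matrix $(T(\Pi^k))_{T\in\cT,\,k\leq r}$. The images of $\theta_1,\ldots,\theta_r$ form a basis of the projection of $\Lambda$ to $\cO_L^r$, so $\sum_{k\leq r}v_p(\delta_k)\leq v_p(\Delta)$. By Lemma \ref{sturm} (\ref{st3}), the $S_k$ are exactly the simultaneous eigenspaces of $\cT$. The group $\mathrm{Gal}(\bar\bQ/E)$ permutes the systems of eigenvalues and preserves their multiplicities, so it permutes the first $r$ of them. Thus $\Delta^2$ is a non-zero integer of $E$, whose conjugates have absolute value at most $(Ns^{Cs})^{2r}$. Taking its norm to $\bQ$, we obtain $v_p(\Delta)\leq Crs\log s$. Since $\sum_rr(m_r-m_{r+1})=N$, the proposition follows from (\ref{abel}).
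\end{proof}

\section{Higher powers and the distribution of slopes}\label{powers}

We begin by iterating Proposition \ref{transv} along the ray $y(\tau)=y^0+\tau\omega_i$ of Subsection \ref{apt}.

\begin{prop}\label{drift}
There exists a constant $C_2$ with the following property. Let $q\geq1$ be an integer and let $x$ be a real number with $x+C_2q\log s\leq h_i$. If $\phi\in S$ satisfies $\|\phi\|_{y(\tau_1)}\geq p^{-\tau_1x}\|\phi\|$, then
\[
\|U_i^q\phi\|\geq p^{-q(x+C_2q\log s)}\|\phi\|.
\]
\end{prop}
\begin{proof}
Assume $\phi\neq0$. Put $\tau_0=0$, $\phi_l=\Theta_l\cdots\Theta_1\phi$ and
\[
v_l(\tau)=-\log\|\phi_l\|_{y(\tau)}\qquad(\tau_l\leq\tau\leq\tau_{l+1}).
\]
The number $\sigma=\min_l(\tau_{l+1}-\tau_l)$ is positive and depends only on $y^0$ and $i$. Put
\[
x_l=x+l\,((2C_1+1)\sigma^{-1}+c)\log s.
\]
If $C_2$ is large enough, then $x_{qr}\leq h_i$, where $r=i(n-i)$. We show by induction on $l\leq qr$ that
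\begin{equation}\label{rate}
v_l(\tau_{l+1})-v_l(\tau_l)\leq x_l(\tau_{l+1}-\tau_l).
\end{equation}
For $l=0$ this is the hypothesis.

Suppose (\ref{rate}) for some $l<qr$. Put $z=y(\tau_{l+1})$ and $h=x_l+(C_1+1)\sigma^{-1}\log s$, so that $h+c\leq x_{l+1}\leq h_i$. In coordinates adapted to the wall through $z$, we have
\[
\|\phi_l^{>h}\|_z\leq p^{-h(\tau_{l+1}-\tau_l)}\|\phi_l\|_{y(\tau_l)}\leq s^{-C_1-1}\|\phi_l\|_z
\]
by (\ref{rate}). In particular, $\|\phi_l^{\leq h}\|_z=\|\phi_l\|_z$. We apply Proposition \ref{transv} to $\phi_l^{\leq h}$. By (\ref{thetanorm}), the contribution of $\phi_l^{>h}$ is strictly smaller than the resulting lower bound. Therefore
\[
\|\phi_{l+1}^{\leq h+c}\|_z\geq s^{-C_1}\|\phi_l\|_z.
\]
For $\tau_{l+1}\leq\tau\leq\tau_{l+2}$, this implies
\begin{equation}\label{step}
v_{l+1}(\tau)\leq v_l(\tau_{l+1})+C_1\log s+(h+c)(\tau-\tau_{l+1}).
\end{equation}
We also have $v_{l+1}(\tau_{l+1})\geq v_l(\tau_{l+1})$ by (\ref{thetanorm}). Since $h+c+C_1\sigma^{-1}\log s\leq x_{l+1}$, we obtain (\ref{rate}) for $l+1$.

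Adding (\ref{rate}) for $l=0$ and the inequalities (\ref{step}) gives
\[
v_{qr}(q)\leq v_0(0)+qrC_1\log s+qx_{qr}.
\]
The left-hand side equals $-\log\|U_i^q\phi\|$ by (\ref{shift}) and (\ref{walk}), and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Using coordinates, choose a basis $e_1,\ldots,e_N$ of $S$ which is orthogonal for all the norms $\|\cdot\|_y$ with $y$ in the closure of $\fra_0$, and which satisfies $\|e_l\|_y=p^{-\langle\lambda-\mu_l,y\rangle}$ for weights $\mu_l$ of $V_\lambda$. The distribution of the vectors $d(\mu_l)$ is $m_\lambda$.

We start with the first inequality of (\ref{main-quant}). The points $0$ and $\omega_i$ lie in the closure of $\fra_0$, and $\|U_i\phi\|_0\leq\|\phi\|_{\omega_i}$ by (\ref{shift}). Hence the norm
\[
A(\phi)=\max\big(\|\phi\|_0,\ \max_ip^{\xi_i}\|U_i\phi\|_0\big)
\]
satisfies $\vol(A/\|\cdot\|_0)\leq\sum_l\Phi_\xi(d(\mu_l))$. Take a complete flag of $S$ stable under the $U_i$. On a graded piece of slope $\nu$, the norm induced by $A$ is at least $p^{\Phi_\xi(\nu)}$ times the norm induced by $\|\cdot\|_0$. By (N2), we obtain $\int\Phi_\xi\,dm_\chi\leq\int\Phi_\xi\,dm_\lambda$.

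For the second inequality, put $q=\lceil s^{1/2}\rceil$. Subtracting $C_2q\log s$ from each $\xi_i$ changes $\Phi_\xi$ by at most this amount, so we may assume $\xi_i+C_2q\log s\leq h_i$. Define two norms on $S$ by
\begin{align*}
B(\phi)&=\max\big(\|\phi\|,\ \max_ip^{q\xi_i}\|U_i^q\phi\|\big),\\
B_*(\phi)&=\max\big(\|\phi\|_*,\ \max_ip^{q\xi_i}\|U_i^q\phi\|_*\big).
\end{align*}
We estimate $\vol(B/\|\cdot\|)$ from below and from above.

Order the basis so that the numbers $\epsilon_l=\Phi_\xi(d(\mu_l))$ are non-increasing. Suppose $\epsilon_m>0$, and let $\phi\neq0$ lie in the span of $e_1,\ldots,e_m$. Choose $l\leq m$ such that the component of $\phi$ along $e_l$ has norm $\|\phi\|$. For some $i$ we have $d_i(\mu_l)\leq\xi_i-\epsilon_m$. Then Proposition \ref{drift} applies to this $i$ with $x=\xi_i-\epsilon_m$, and gives
\[
B(\phi)\geq p^{q(\epsilon_m-C_2q\log s)}\|\phi\|.
\]
This inequality is trivial if $\epsilon_m=0$. By (N1), we obtain
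\begin{equation}\label{lower}
\vol(B/\|\cdot\|)\geq qN\int\Phi_\xi\,dm_\lambda-C_2Nq^2\log s.
\end{equation}

The norms $B$ and $B_*$ are the pull-backs of weighted maximum norms on $S^{\oplus n}$ by the injection $\phi\mapsto(\phi,U_1^q\phi,\ldots,U_{n-1}^q\phi)$. By (N2) and Proposition \ref{congruence},
\begin{equation}\label{compare}
\vol(B/B_*)\leq n\,\vol(\|\cdot\|/\|\cdot\|_*)\leq CNs\log s.
\end{equation}

Next, decompose $S_\Pi=\bigoplus_\nu S_{\Pi,\nu}$ according to slopes. The minimal polynomial $Q$ of $U_i$ on $S_\Pi$ has degree at most $n!$, and its roots have valuations in $[0,Cs]$. Write $Q=Q_1Q_2$ with monic factors, where $Q_1$ collects the roots of valuation $\nu_i$. The resultant of $Q_1$ and $Q_2$ has valuation at most $Cs$ and lies in the ideal which they generate over $\cO_L$. As the $U_i$ have norm at most one, the projection onto $S_{\Pi,\nu}$ has norm at most $p^{Cs}$ for $\|\cdot\|_*$. Moreover, the coefficient of $X^l$ in the remainder of $X^q$ modulo $Q_1$ has valuation at least $(q-l)\nu_i$. Hence $U_i^q$ has norm at most $p^{-q\nu_i+Cs}$ on $S_{\Pi,\nu}$. We thus have
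\[
B_*(\phi)\leq p^{Cs}\max_{\Pi,\nu}p^{q\Phi_\xi(\nu)}\|\phi_{\Pi,\nu}\|_*,\qquad
\max_{\Pi,\nu}\|\phi_{\Pi,\nu}\|_*\leq p^{Cs}\|\phi\|_*.
\]
Since $\|\cdot\|_*\leq\|\cdot\|$, it follows that
\begin{equation}\label{upper}
\vol(B_*/\|\cdot\|)\leq qN\int\Phi_\xi\,dm_\chi+CNs.
\end{equation}
Combining (\ref{lower}), (\ref{compare}) and (\ref{upper}), we find
\[
\int\Phi_\xi\,dm_\lambda-\int\Phi_\xi\,dm_\chi\leq C\Big(q+\frac sq\Big)\log s,
\]
which proves (\ref{main-quant}).

We turn to (\ref{main-reg}) and (\ref{main-box}). Put $\Omega=\bR^{n-1}$ in the first case and $\Omega=\Omega_\kappa$ in the second. By (\ref{crude}), the rescaled measures $m_\chi$ are supported in a fixed compact set. It suffices to show that any weak limit point $m$ of them agrees with $\mathrm{DH}_\kappa$ on $\Omega$. By (\ref{main-quant}), these two probability measures give the same integral to $\Phi_\xi$ for all $\xi\in\Omega$. The right derivative of $\int\Phi_\xi\,dm$ with respect to $\xi$ in the direction $(1,\ldots,1)$ is
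\[
1-m(\{x\mid x_i>\xi_i\text{ for all }i\}),
\]
and similarly for $\mathrm{DH}_\kappa$. By inclusion and exclusion, the two measures agree on every box $\prod_i(\xi_i,\xi_i']$ with $\xi'\in\Omega$. Hence they agree on $\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unram}]
The slopes on $S^\ur$ have non-negative entries, because $\|T_i\phi\|_0\leq\|\phi\|_{\omega_i}\leq\|\phi\|_0$. We also have $\dim S(1)=[\GL_n(\bZ_p):I]\dim S^\ur$. By Theorem \ref{main} (\ref{main-box}), it is therefore enough to show that any vector $x$ with $0\leq x_i<(\lambda_i-\lambda_{i+1})/2$ for all $i$ has the same multiplicity as a slope on $S(1)$ and on $S^\ur$.

We check this for each irreducible constituent $\pi_\frp$ of $\cA$ with a non-zero $I$-fixed vector, using the standard description of such representations (see \cite{Cas}). The representation $\pi_\frp$ is a subquotient of a normalized unramified principal series, with parameters $\beta_1,\ldots,\beta_n$. Put $\gamma_i=\langle\lambda,\omega_i\rangle+i(n-i)/2$. On the $I$-fixed vectors of the principal series, the systems of eigenvalues of the $U_i$ are $(p^{\gamma_i}\beta_{\sigma(1)}\cdots\beta_{\sigma(i)})_i$, one for each permutation $\sigma$. On the spherical vector, $T_i$ acts by $p^{\gamma_i}$ times the $i$-th elementary symmetric function of the $\beta_a$. The equality (\ref{shift}) for $i=n$ shows that $v_p(\beta_1\cdots\beta_n)=-\gamma_n$.

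Put $x_0=x_n=\gamma_0=0$ and $b_i=x_i-\gamma_i$. Then
\[
b_{i+1}-2b_i+b_{i-1}=x_{i+1}-2x_i+x_{i-1}+\lambda_i-\lambda_{i+1}+1>1.
\]
The system attached to $\sigma$ has slope $x$ if and only if $v_p(\beta_{\sigma(i)})=b_i-b_{i-1}$ for all $i$. By the theory of Newton polygons, the spherical vector has slope $x$ if and only if the same equalities hold for some $\sigma$. When they hold, the valuations of the $\beta_a$ differ pairwise by more than one. Then $\sigma$ is unique, and the principal series is irreducible, hence equal to $\pi_\frp$. Thus $x$ occurs exactly once on both $\pi_\frp^I$ and $\pi_\frp^{\GL_n(\bZ_p)}$, or on neither. This proves the corollary.
\end{proof}

\begin{thebibliography}{LTXZ}

\bibitem[AIP]{AIP} F. Andreatta, A. Iovita and V. Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. 181 (2015).

\bibitem[AST]{AST} R. M. Asherova, Yu. F. Smirnov and V. N. Tolstoy, \emph{Projection operators for simple Lie groups}, Theoret. and Math. Phys. 8 (1971).

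\bibitem[BP]{BP} J. Bergdall and R. Pollack, \emph{Slopes of modular forms and the ghost conjecture}, Int. Math. Res. Not. (2019).

\bibitem[Br]{Br} F. Brumley, \emph{Effective multiplicity one on $\GL_N$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. 128 (2006); arXiv:math/0306052.

\bibitem[Car]{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

\bibitem[Cas]{Cas} W. Casselman, \emph{The unramified principal series of $p$-adic groups I}, Compositio Math. 40 (1980).

\bibitem[Ch]{Ch} G. Chenevier, \emph{Familles $p$-adiques de formes automorphes pour $\GL_n$}, J. Reine Angew. Math. 570 (2004).

\bibitem[DK]{DK} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).

\bibitem[DR]{DR} B. Dwork and P. Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980).

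\bibitem[EH]{EH} D. Eisenbud and J. Harris, \emph{Divisors on general curves and cuspidal rational curves}, Invent. Math. 74 (1983).

\bibitem[Fa]{Fa} L. Fargues, \emph{La filtration canonique des points de torsion des groupes $p$-divisibles}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[GI]{GI} O. Goldman and N. Iwahori, \emph{The space of $p$-adic norms}, Acta Math. 109 (1963).

\bibitem[Go]{Go} F. Q. Gouv\^ea, \emph{Where the slopes are}, J. Ramanujan Math. Soc. 16 (2001).

\bibitem[Gu]{Gu} L. Guerberoff, \emph{Modularity lifting theorems for Galois representations of unitary type}, Compos. Math. 147 (2011).

\bibitem[Ha]{Ha} S. Hattori, \emph{Canonical subgroups via Breuil-Kisin modules}, Math. Z. 274 (2013).

\bibitem[He]{He} G. J. Heckman, \emph{Projections of orbits and asymptotic behavior of multiplicities for compact connected Lie groups}, Invent. Math. 67 (1982).

\bibitem[Ka]{Ka} N. M. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350, Springer, 1973.

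\bibitem[La]{La} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in: On the stabilization of the trace formula, International Press, 2011.

\bibitem[LTXZ]{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

\bibitem[LWX]{LWX} R. Liu, D. Wan and L. Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. 166 (2017).

\bibitem[MP]{MP} M. R. Murty and H. Pasten, \emph{Modular forms and effective Diophantine approximation}, J. Number Theory 133 (2013).

\bibitem[RZ]{RZ} R. Ren and B. Zhao, \emph{Spectral halo for Hilbert modular forms}, arXiv:2005.14267.

\bibitem[Wa]{Wa} L. Wang, \emph{The local and global ghost theorems in the non-generic case}, arXiv:2609.16714.

\bibitem[Ye]{Ye} L. Ye, \emph{Slopes in eigenvarieties for definite unitary groups}, arXiv:2004.12490.

\end{thebibliography}

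\end{document}
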